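\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pname}{\textsc}

\title{Optimal Inapproximability of\\Fixed-Parameter Directed Steiner Network Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \pname{Directed Steiner Network} we are given a weighted digraph and $d$ ordered pairs on $k$ terminals, and we seek a cheapest subgraph connecting every pair. We prove that, for every $\eps>0$, it is W[1]-hard to approximate this problem within $d^{1/2-\eps}$ or within $k^{1-\eps}$. Both exponents are optimal. In particular, unless $\mathrm{FPT}=\mathrm{W}[1]$, the exponent of the polynomial-time $O(d^{1/2+\eps})$-approximation of Chekuri, Even, Gupta, and Segev cannot be lowered, even in time $f(k)\cdot n^{O(1)}$. This was previously known only under an average-case hypothesis on planted cliques, while the best worst-case exponent was $1/4$ and relied on (Gap-)ETH [Dinur and Manurangsi, \textit{ITCS} 2018].

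We also strengthen the FPT/W[1]-hard dichotomy of Feldmann and Marx for restricted demand patterns: \emph{every} hard case is W[1]-hard to approximate within $2-\eps$. This is tight, for example for \pname{Strongly Connected Steiner Subgraph}. For every recursively enumerable class of patterns in which each terminal is a source or a target, we determine the best constant ratio achievable in FPT time, if there is one, and it is always an integer. Our reductions are deterministic and use no PCP theorem. The main tool is a rigidity theorem for dense families of paths.
\end{abstract}

\section{Introduction}

\pname{Directed Steiner Network (DSN)} is the basic connectivity problem of directed network design. An instance consists of a digraph $G$ on $n$ vertices with non-negative edge costs, and a digraph $H$, the \emph{pattern}, on a set $R\subseteq V(G)$ of $k$ \emph{terminals}. The $d$ edges of $H$ are the \emph{demands}. A solution is a subgraph of $G$ with an $s\to t$ path for each demand $st$, and its cost is to be minimized. Two special cases have been studied extensively. When $H$ is an out-star we obtain \pname{Directed Steiner Tree (DST)}, which is fixed-parameter tractable (FPT) for parameter $k$ by the algorithm of Dreyfus and Wagner~\cite{DW}. When $H$ is strongly connected we obtain \pname{Strongly Connected Steiner Subgraph (SCSS)}, which is W[1]-hard~\cite{GNS}. The general problem can be solved in time $n^{O(d)}$~\cite{FR}.

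If we insist on polynomial or FPT running time, then the known guarantees are weak. Chekuri et al.~\cite{CEGS}, improving on Charikar et al.~\cite{CCC}, gave a polynomial-time $O(d^{1/2+\eps})$-approximation. In FPT time one can split the pattern into stars and solve each of them optimally, which gives ratio $k$ for DSN and ratio $2$ for SCSS~\cite{CHK}. Can one do substantially better? The evidence so far rests on strong hypotheses. Dinur and Manurangsi~\cite{DM} excluded ratio $d^{1/4-o(1)}$ in polynomial time under the Exponential Time Hypothesis (ETH), and in FPT time under the stronger Gap-ETH. Manurangsi et al.~\cite{MRS} excluded ratio $o(\sqrt d)$ under an average-case assumption, the Strongish Planted Clique Hypothesis. The optimality of ratio $2$ for SCSS was proved under Gap-ETH~\cite{CFM}. Moreover, two refutations of ETH were announced in October 2026 (see~\cite{Mol} for an account), and if they are correct then the bounds based on ETH and Gap-ETH are vacuous.

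Our main result determines the exponent under the assumption $\mathrm{FPT}\neq\mathrm{W}[1]$, the same one that is used to exclude exact algorithms.

\begin{thm}\label{thm:main}
For every $\eps>0$, it is \textup{W[1]}-hard for parameter $k$ to approximate DSN within $k^{1-\eps}$, and within $d^{1/2-\eps}$. This holds even if $G$ is acyclic, all edges have cost $1$, and the pattern consists of all edges from one set of terminals to a disjoint second set.
\end{thm}

We then ask for which patterns approximation helps. Given a class $\mc H$ of digraphs, $\mc H$-DSN denotes the problem in which the pattern must belong to $\mc H$. Feldmann and Marx~\cite{FM} found exactly when this problem can be solved optimally in FPT time, in terms of the following notion.

\begin{dfn}[\cite{FM}]
A \emph{$\lambda$-caterpillar} consists of $\lambda$ vertex-disjoint stars, either all out-stars or all in-stars, and a directed path on their roots. A pattern belongs to $\mc C_{\lambda,\delta}$ if all but at most $\delta$ of its edges form a $\lambda_0$-caterpillar with $\lambda_0\le\lambda$. Patterns with isomorphic transitive closures are \emph{transitively equivalent}, and $\mc C^*_{\lambda,\delta}$ is the closure of $\mc C_{\lambda,\delta}$ under this equivalence.
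\end{dfn}

They proved that, for recursively enumerable $\mc H$, the problem $\mc H$-DSN is FPT if $\mc H$ lies in some $\mc C^*_{\lambda,\delta}$, and is W[1]-hard otherwise. One might hope that some hard classes close to this boundary admit an approximation scheme. We show that none does: the achievable ratio jumps from $1$ to at least $2$.

\begin{thm}\label{thm:dichotomy}
Let $\mc H$ be a recursively enumerable class of patterns that is not contained in $\mc C^*_{\lambda,\delta}$ for any $\lambda,\delta$. For every $\eps>0$, it is \textup{W[1]}-hard for parameter $k$ to approximate $\mc H$-DSN within $2-\eps$.
\end{thm}

For a large family of classes we can locate the threshold exactly. Call a pattern \emph{one-way} if each of its vertices has in-degree $0$ or out-degree $0$. Every DSN instance can be given a one-way pattern by attaching a private source and a private target to each terminal. For a class $\mc H$ of one-way patterns, let $\rho(\mc H)$ be the least integer $q\ge1$ for which there is a $\delta$ such that, in every $H\in\mc H$, all but at most $\delta$ edges can be covered by at most $q$ vertices. If there is no such $q$, let $\rho(\mc H)=\infty$.

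\begin{thm}\label{thm:oneway}
Let $\mc H$ be a recursively enumerable class of one-way patterns, and let $\rho=\rho(\mc H)$.
\begin{enumerate}
\item If $\rho<\infty$, then $\mc H$-DSN has an FPT $\rho$-approximation for parameter $k$.
\item For every constant $\alpha$ with $1\le\alpha<\rho$, it is \textup{W[1]}-hard for parameter $k$ to approximate $\mc H$-DSN within $\alpha$.
\end{enumerate}
\end{thm}

Assuming $\mathrm{FPT}\ne\mathrm W[1]$, these theorems have the following consequences.
\begin{itemize}
\item The best FPT ratio for SCSS is exactly $2$. Hence the constant in Theorem~\ref{thm:dichotomy} cannot be increased.
\item If each of $q$ sources has to reach all remaining terminals, then for constant $q$ the best FPT ratio is exactly $q$. In the worst case, nothing is better than computing the $q$ trees independently.
\item Feldmann and Marx noticed that adding demands can make the problem easier. This effect can be arbitrarily large. For $q$ disjoint out-stars the best FPT ratio is $q$, but $q-1$ further demands turn the pattern into a caterpillar, which can be solved exactly.
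\end{itemize}
For classes that are not one-way we do not determine the threshold in general. It remains open which of them admit a constant ratio, and whether their thresholds are integers as well.

\subsection{Our techniques}

The lower bounds on DSN mentioned above start from a binary constraint satisfaction problem that already has a gap, and turn each constraint into a demand. Whether such gap problems are W[1]-hard is the Parameterized Inapproximability Hypothesis~\cite{LRSZ}, which to our knowledge is open. We avoid it by using long paths, so that a single demand takes part in checking all constraints of the source instance.

We encode a clique as an $h\times h$ matrix $X$ whose rows have $O(h+\log n)$ bits each. The network of Theorem~\ref{thm:main} has $2h$ layers of \emph{sites}, and each site $u$ comes with a vector $p_u$. In alternate layers, a solution is supposed to buy an edge representing $X^{\mathsf T}p_u$ or $Xp_u$. A step from site $u$ to site $v$ is possible only if the two edges agree on the number $p_u^{\mathsf T}Xp_v$. Each odd layer also checks one row of $X$.

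To obtain the optimal exponent we must handle solutions that buy $k^{1-\eps}$ edges per site. These edges need not come from matrices at all, and even if they do, a path could switch to a different matrix in every layer. Picking one random edge per site does not help, as it destroys almost every path. We instead view the agreements between the bought edges as one linear system, and prove in Section~\ref{sec:rigid} that it has a rigid part. Roughly speaking, if the paths outnumber the bought edges by a factor of $h^2$ times a polylogarithmic term, then some subfamily of \emph{entire} paths forces all its edges to come from one matrix. This matrix passes the checks of all layers. The reduction is given in Section~\ref{sec:main}.

The other two theorems need a different construction, given in Section~\ref{sec:hubs}, since there may be only two sources. Each source runs a tree-shaped protocol that commits to the rows of $X$ one at a time and applies its own linear test. If two sources share an edge at a leaf, they have almost certainly committed to the same matrix. That matrix then passes a test which is independent of its choice. In Section~\ref{sec:classes} we combine this construction with the list of obstructions from~\cite{FM}.

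\subsection{Related work}

\paragraph{Hardness of approximation.}
Dodis and Khanna~\cite{DK} excluded a polynomial-time ratio of $2^{\log^{1-\eps}n}$ for DSN, unless NP has quasi-polynomial algorithms. Hoppenworth et al.~\cite{HLMT} give a recent summary of the lower bounds. Under $\mathrm{FPT}\neq\mathrm W[1]$, the strongest bound against FPT algorithms that we are aware of is an arbitrary constant factor, for unrestricted patterns. It follows by applying the reduction of~\cite{DK} to the Average Baby PIH, which was formulated by Guruswami et al.~\cite{GRS} and proved by Liu et al.~\cite{LCLLZ}. The factor in~\cite{MRS} is slightly larger than ours, but it needs the assumption that planted cliques cannot be detected in time $n^{o(\log n)}$. Writing vertex names as short vectors and checking them by linear fingerprints is an established way of creating parameterized gaps; see~\cite{KLM,Lin,CFLL}.

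\paragraph{Rigidity.}
Our linear system is that of bipartite rigidity, due to Kalai et al.~\cite{KNN}. Garamv\"olgyi et al.~\cite{GJJV} proved that highly connected bipartite graphs are rigid when every vertex has its own generic vector. That theorem does not apply here, because all edges bought at one site share a vector. Certifying rigidity by a partition into classes that pairwise induce connected graphs follows Lew et al.~\cite{LNPR} and Krivelevich et al.~\cite{KLeM}. To find the partition we adapt Mader's minimal-subgraph argument~\cite{Mad} and the connector paths of Censor-Hillel et al.~\cite{CGK}.

\paragraph{Unique paths.}
The layout of the sites is the standard layered graph built from Behrend's sphere construction~\cite{Beh}. Graphs of this kind underlie lower bounds for shortcuts and spanners~\cite{Hes,AB}.

\subsection{Preliminaries}

We write $[m]=\{1,\dots,m\}$, and $y(i)$ for the $i$-th coordinate of a vector $y$. Logarithms are to base $2$, and paths are simple. A vertex is a \emph{source} if its in-degree is $0$ and a \emph{target} if its out-degree is $0$.

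In \pname{Multicoloured Clique} the vertices of a graph are partitioned into $V_1,\dots,V_\kappa$, and we ask for a clique meeting every class. The problem is W[1]-hard for parameter $\kappa$~\cite{FHRV}. We say that it is \emph{W[1]-hard to approximate} a problem \emph{within $\alpha$} if a parameterized reduction from \pname{Multicoloured Clique} produces an instance and a budget, such that yes-instances have a solution within the budget and no-instances have no solution within $\alpha$ times the budget. An FPT $\alpha$-approximation then implies $\mathrm{FPT}=\mathrm W[1]$.

Both of our constructions start from the following problem, which we call \pname{Row Selection}. The input consists of sets $S_1,\dots,S_h\subseteq\{0,\dots,\sigma\}^h$ and a linear subspace $C\subseteq\Q^h$. An $h\times h$ matrix is \emph{valid} if its $i$-th row lies in $S_i$ for every $i$ and all its columns lie in $C$. The question is whether a valid matrix exists.

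\begin{lem}\label{lem:rows}
An instance of \pname{Multicoloured Clique} with $n_0$ vertices and $\kappa\ge2$ non-empty classes can be transformed in polynomial time into an equivalent instance of \pname{Row Selection} with $h=\kappa+\binom\kappa2$, $|S_i|\le n_0^2$, and $\sigma^h\le4^hn_0^2$.
\end{lem}
\begin{proof}
Let $b=\lceil n_0^{1/h}\rceil\le 2n_0^{1/h}$ and $\sigma=b^2$. Fix an injection $\pi$ from the vertices to $\{0,\dots,b-1\}^h$. Index the rows by the numbers $i\in[\kappa]$ and the pairs $ij$ with $i<j$. Let $S_i=\pi(V_i)$, and let $S_{ij}$ contain $b\pi(u)+\pi(v)$ for every edge $uv$ with $u\in V_i$ and $v\in V_j$. Let $C$ be given by the equations $z(ij)=b\,z(i)+z(j)$.

If row $i$ of a matrix is $\pi(v_i)$ for each $i$, then its columns lie in $C$ exactly if row $ij$ is $b\pi(v_i)+\pi(v_j)$ for all $i<j$. Since base-$b$ representations are unique, this vector is in $S_{ij}$ exactly if $v_iv_j$ is an edge.
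\end{proof}

We call a number \emph{small} if it is bounded by a computable function of $h$. The bound on $\sigma^h$ will be used as follows: if $P$ is small, then the number of vectors in $\{0,\dots,P\sigma\}^h$ is at most a small multiple of $n_0^2$. A parameterized reduction can therefore list all of them.

\section{The rigidity of dense path families}\label{sec:rigid}

The graphs of this section are undirected. A \emph{coloured graph} is a bipartite graph $\Gamma$ with sides $A$ and $B$, in which each vertex $v$ has a colour $\chi(v)$ from a finite set, and no colour occurs on both sides. Many vertices may have the same colour. Each colour $u$ carries a vector $p_u\in\Q^h$.

An assignment of vectors $y_v\in\Q^h$ to the vertices is \emph{consistent} if
\begin{equation}\label{eq:consistent}
\ip{y_a}{p_{\chi(b)}}=\ip{p_{\chi(a)}}{y_b}\qquad\text{for every edge $ab$ with $a\in A$ and $b\in B$.}
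\end{equation}
Every matrix $X\in\Q^{h\times h}$ \emph{induces} a consistent assignment, namely $y_a=X^{\mathsf T}p_{\chi(a)}$ for $a\in A$ and $y_b=Xp_{\chi(b)}$ for $b\in B$.

\begin{dfn}
A coloured graph is \emph{rigid} if every consistent assignment is induced by a matrix, and for every vertex the vectors $p_{\chi(v)}$ of its neighbours $v$ span $\Q^h$.
\end{dfn}

We need the vectors to be in sufficiently general position. Take an indeterminate $\xi_{u,i}$ for each colour $u$ and each $i\in[h]$, and call a matrix \emph{symbolic} if each entry is $0$ or of the form $\pm\xi_{u,i}$. The vectors $p_u$ are \emph{$g$-generic} if every square symbolic matrix of order at most $g$ whose determinant is a non-zero polynomial remains non-singular after substituting $\xi_{u,i}=p_u(i)$. By considering minors we obtain:
\begin{equation}\label{eq:rank}
\parbox{0.85\textwidth}{for a symbolic matrix with at most $g$ columns, no substitution of rational numbers gives a larger rank than the substitution of $g$-generic vectors.}
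\end{equation}
Genericity requires that finitely many non-zero polynomials do not vanish. So $g$-generic vectors with positive integer coordinates exist, and exhaustive search finds them in time bounded by a computable function of $g$, $h$, and the number of colours.

The goal of this section is the following theorem. A family of paths in a coloured graph is \emph{linear} if each path has at least one edge and any two paths have at most one colour in common.

\begin{thm}\label{thm:rigid}
Let $w\ge\max\{h,4\}$ be an integer, and consider a coloured graph with at most $w$ vertices and $hw$-generic vectors. Every linear family of more than $32h^2w\log^4w$ paths has a non-empty subfamily whose union is rigid.
\end{thm}

We first find a subfamily whose union cannot be disconnected by deleting few colours. Then we group its colours into $h$ well-connected classes, and finally we bound the dimension of the solution space of~\eqref{eq:consistent}. Call a non-empty coloured graph \emph{$t$-robust} if the neighbours of each vertex have at least $t$ different colours, and deleting all vertices of any set of at most $t$ colours leaves at most one component.

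\begin{lem}\label{lem:robust}
Let $t>0$. In a coloured graph with at most $w$ vertices, every linear family of more than $tw\log w$ paths has a non-empty subfamily whose union is $t$-robust.
\end{lem}
\begin{proof}
Let $\varphi(x)=tx\log x$ and $\varphi(0)=0$. This function is non-decreasing on the non-negative integers. Choose an inclusion-wise minimal subfamily $\mc Q$ with $|\mc Q|>\varphi(|V|)$, where $V$ is the vertex set of the union $\Gamma$ of $\mc Q$. Then $\mc Q$ is non-empty and $|V|\ge2$.

For a proper subset $U$ of $V$, the paths of $\mc Q$ inside $U$ form a proper subfamily, so there are at most $\varphi(|U|)$ of them. Hence, if $1\le|U|\le|V|/2$, the number of paths of $\mc Q$ meeting both $U$ and $V\setminus U$ is larger than
\begin{equation}\label{eq:cut}
\varphi(|V|)-\varphi(|U|)-\varphi(|V|-|U|)\;\ge\; t|U|\log\frac{|V|}{|U|}\;\ge\; t|U|.
\end{equation}

Taking $U=\{v\}$ shows that more than $t$ paths contain $v$. Pick a neighbour of $v$ on each. These neighbours have colours different from $\chi(v)$. By linearity their colours are also pairwise different, as the paths already share $\chi(v)$.

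Now suppose that deleting a set $T$ of at most $t$ colours from $\Gamma$ leaves two or more components. Let $U$ be the vertex set of a smallest one, so that $|U|\le|V|/2$. A path meeting both $U$ and $V\setminus U$ contains a vertex $v\in U$ and a vertex of some colour $u\in T$. Since $\chi(v)\ne u$, linearity implies that each pair $(v,u)$ occurs for at most one path. So there are at most $t|U|$ such paths, contradicting~\eqref{eq:cut}.
\end{proof}

For a map $\psi$ from the colours to $[h]$, let $A_i$ and $B_i$ be the sets of vertices $v$ in $A$ and in $B$, respectively, with $\psi(\chi(v))=i$.

\begin{lem}\label{lem:partition}
Let $w\ge\max\{h,4\}$ and $t=32h^2\log^3w$, and let $\Gamma$ be $t$-robust with at most $w$ vertices. There is a map $\psi$ such that, for all $i,j\in[h]$, the graph $\Gamma[A_i\cup B_j]$ is connected and every vertex of $\Gamma$ has a neighbour in $A_i\cup B_j$.
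\end{lem}
\begin{proof}
Let $L=\lceil\log w\rceil$ and $\theta=1/(h(L+1))$. Each colour $u$ independently picks a uniformly random pair in $[h]\times\{0,\dots,L\}$. The first entry is $\psi(u)$, and the second is the \emph{round} of $u$.

Fix $i,j\in[h]$. Let $Z_s$ be the set of vertices of $A_i\cup B_j$ whose colour has round at most $s$, so that $Z_0\subseteq\dots\subseteq Z_L=A_i\cup B_j$. Each $Z_s$ is a union of colour classes. The classes join $Z_0$ independently with probability $\theta$. Conditioned on $Z_0,\dots,Z_s$, the classes outside $Z_s$ join $Z_{s+1}$ independently with probability at least $\theta$.

By robustness, the probability that some vertex has no neighbour in $Z_0$ is at most $w(1-\theta)^t\le we^{-\theta^2t/2}$. Assume from now on that every vertex has such a neighbour. Suppose that $\Gamma[Z_s]$ is disconnected for some $s<L$, and let $K$ be the vertex set of one of its components. A \emph{connector} is a path from $K$ to $Z_s\setminus K$ with one or two internal vertices, all outside $Z_s$.

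\begin{claim}
There are at least $t/2$ connectors such that no colour occurs on internal vertices of two of them.
\end{claim}
\begin{proof}
Suppose that we have found fewer than $t/2$ such connectors. Their internal vertices have fewer than $t$ colours, none of which occurs in $Z_s$. Deleting these colours leaves a connected graph $\Gamma'$ containing $Z_s$. Let $K^+$ consist of $K$ and its neighbours in $\Gamma'$, and note that $K^+\cap Z_s=K$. As $Z_s\neq K$, some edge $vv'$ of $\Gamma'$ has $v\in K^+$ and $v'\notin K^+$. Then $v$ is a neighbour of $K$ outside $Z_s$. If $v'\in Z_s$, we obtain a connector with internal vertex $v$. Otherwise $v'$ has a neighbour in $Z_0$, which is not in $K$ because $v'\notin K^+$, and we obtain a connector with internal vertices $v$ and $v'$. In both cases the new connector lies in $\Gamma'$, so it can be added to the collection.
\end{proof}

Each of these connectors is contained in $Z_{s+1}$ with probability at least $\theta^2$, independently of the others. Hence, except with probability $we^{-\theta^2t/2}$, every component of $\Gamma[Z_s]$ is joined to another one in $\Gamma[Z_{s+1}]$. No new components arise, as every vertex has a neighbour in $Z_0$. So, unless one of these failures occurs, the number of components at least halves in each round until it is $1$, and $\Gamma[Z_L]$ is connected.

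We have $L+1\le2\log w\le w$, and therefore $\theta^2t/2\ge4\log w$. Summing over all rounds and all pairs $i,j$, the probability of any failure is at most
\[
h^2(L+1)\,w\,e^{-\theta^2t/2}\le w^4e^{-4\log w}<1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Apply Lemma~\ref{lem:robust} with $t=32h^2\log^3w$. Let $\Gamma$ be the union of the resulting subfamily, and let $\psi$ be given by Lemma~\ref{lem:partition}. We compare the generic vectors with the \emph{special} substitution, in which $p_u$ is replaced by the $\psi(u)$-th unit vector.

Under the special substitution, all $h$ unit vectors occur among the neighbours of any vertex. By~\eqref{eq:rank}, the generic vectors of these neighbours span $\Q^h$.

Next regard~\eqref{eq:consistent} as a homogeneous linear system in the at most $hw$ unknowns $y_v(i)$. Its coefficient matrix arises from a symbolic matrix by substitution. Under the special substitution, the equation of an edge $ab$ with $a\in A_i$ and $b\in B_j$ reads $y_a(j)=y_b(i)$. As $\Gamma[A_i\cup B_j]$ is connected, the unknowns $y_a(j)$ with $a\in A_i$ and $y_b(i)$ with $b\in B_j$ must all be equal. Every unknown belongs to one of these $h^2$ groups, so the solution space has dimension at most $h^2$. By~\eqref{eq:rank}, the same bound holds for the generic vectors.

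For the generic vectors, the linear map sending $X$ to its induced assignment is injective, because the vectors $p_{\chi(b)}$ with $b\in B$ span $\Q^h$. Its image has dimension $h^2$, and is therefore the whole solution space.
\end{proof}

\section{A reduction with an almost linear gap: proof of Theorem~\ref{thm:main}}\label{sec:main}

We may assume that $\eps<1/2$. Fix an integer $m\ge5/\eps$, and take an instance of \pname{Row Selection} produced by Lemma~\ref{lem:rows}. Choose a small integer $M$ such that, with $w=M^{2m-3}$,
\begin{equation}\label{eq:M}
M>(2h)^{m+1}\qquad\text{and}\qquad M>32mh^2\log^4w.
\end{equation}
We first use edge costs $0$ and $1$, and pass to unit costs at the end.

\paragraph{Sites and lines.}
The squared Euclidean norm takes at most $mM^2$ values on $[M]^m$. So there is a set $D\subseteq[M]^m$ of at least $M^{m-2}/m$ vectors of equal norm. A \emph{site} is a pair $(\ell,\alpha)$ with $\ell\in[2h]$ and $\alpha\in[2hM]^m$, and $\ell$ is its \emph{layer}. The \emph{successors} of $(\ell,\alpha)$ are the sites of the form $(\ell+1,\alpha+\tau)$ with $\tau\in D$. For each $\alpha\in[M]^m$ and $\tau\in D$, the sites
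\[
(1,\alpha),\ (2,\alpha+\tau),\ \dots,\ (2h,\alpha+(2h-1)\tau)
\]
form a \emph{line}. By~\eqref{eq:M}, the number of sites is $\nu=(2h)^{m+1}M^m<M^{m+1}$, and the number of lines is at least $wM/m>32h^2w\log^4w$.

\begin{lem}\label{lem:lines}
Two lines share at most one site. A line is the only sequence of successive sites that leads from its first site to its last.
\end{lem}
\begin{proof}
Two sites of a line determine $\tau$, and then $\alpha$. For the second statement, let such a sequence take the steps $\tau_1,\dots,\tau_{2h-1}\in D$. Their sum is $(2h-1)\tau$ and all norms are equal, so $\sum_\ell\|\tau_\ell-\tau\|^2=2(2h-1)\|\tau\|^2-2\ip{\sum_\ell\tau_\ell}{\tau}=0$.
\end{proof}

\paragraph{Construction.}
Regard the sites as colours, and compute $hw$-generic vectors $p_u$ with positive integer coordinates. Their largest coordinate $P$ is small. Let $Y=\{0,\dots,hP\sigma\}^h$. Each site has a set of \emph{labels}:
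\begin{itemize}
\item a label of a site in layer $2i-1$, where $i\in[h]$, is a pair $(y,x)\in Y\times S_i$;
\item a label of a site in an even layer is a vector $z\in Y\cap C$.
\end{itemize}
A label $(y,x)$ of a site $u$ in layer $2i-1$ and a label $z$ of a site $v$ in an even layer are \emph{compatible} if
\begin{equation}\label{eq:compatible}
\ip{y}{p_v}=\ip{p_u}{z}\qquad\text{and}\qquad\ip{x}{p_v}=z(i).
\end{equation}

For each site $u$ and each of its labels $\lambda$, the graph $G$ has an edge $e_{u,\lambda}$ of cost $1$. These \emph{label edges} are pairwise vertex-disjoint. There is a terminal $s_u$ for each site $u$ of the first layer and a terminal $t_v$ for each site $v$ of the last layer. The pattern contains all pairs $s_ut_v$. The remaining edges of $G$ have cost $0$, and they go
\begin{itemize}
\item from the head of $e_{u,\lambda}$ to the tail of $e_{v,\lambda'}$, whenever $v$ is a successor of $u$ and the labels $\lambda,\lambda'$ are compatible;
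\item from each $s_u$ to the tails of all label edges of $u$, and to each $t_v$ from the heads of all label edges of $v$;
\item from $s_u$ to $t_v$, whenever no line starts in $u$ and ends in $v$.
\end{itemize}
The graph is acyclic. Its number of vertices is at most a small multiple of $n_0^4$, and $k\le\nu$ is small. Hence this is a parameterized reduction.

\paragraph{Matrix $\Rightarrow$ network.}
Let $X$ be a valid matrix with rows $x_1,\dots,x_h$. Give each site $u$ in layer $2i-1$ the label $(X^{\mathsf T}p_u,x_i)$, and each site $v$ in an even layer the label $Xp_v$. The latter lies in $C$, being a combination of the columns of $X$. These labels satisfy~\eqref{eq:compatible}. The corresponding label edges, together with the edges of cost $0$, thus contain a path along every line. All other demands have a direct edge, so we obtain a solution of cost $\nu$.

\paragraph{Network $\Rightarrow$ matrix.}
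Let $N$ be a solution of cost at most $w$. We show that a valid matrix exists. Define a coloured graph whose vertices are the label edges in $N$, each coloured by its site. Side $A$ consists of the odd layers and side $B$ of the even layers. Two label edges are adjacent if an edge of cost $0$ joins them in $G$. This graph has at most $w$ vertices.

For each line, with first site $u$ and last site $v$, choose an $s_u\to t_v$ path in $N$. There is no edge $s_ut_v$, and no terminal can be an internal vertex of a path. So by Lemma~\ref{lem:lines} the path passes through one label edge at each site of the line, and through no others. These label edges form a path in the coloured graph that visits all $2h$ layers. Again by Lemma~\ref{lem:lines}, the paths obtained from the different lines form a linear family. It has more than $32h^2w\log^4w$ members, and so by Theorem~\ref{thm:rigid} some non-empty subfamily has a rigid union $\Gamma$.

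Assign the vector $y$ to each vertex of $\Gamma$ with label $(y,x)$, and the vector $z$ to each vertex with label $z$. By the first equation of~\eqref{eq:compatible} this assignment is consistent, so it is induced by a matrix $X$. Let $x_1,\dots,x_h$ be the rows of $X$.

Fix $i\in[h]$. Since $\Gamma$ contains an entire path of the family, it has a vertex in layer $2i-1$, say with label $(y,x)$. Consider a neighbour of this vertex in $\Gamma$, and let $v$ be its site. Its label is $z=Xp_v$. The definition of labels and the second equation of~\eqref{eq:compatible} give
\[
Xp_v\in C\qquad\text{and}\qquad\ip{x}{p_v}=z(i)=\ip{x_i}{p_v}.
\]
By rigidity, these vectors $p_v$ span $\Q^h$. Hence the whole image of $X$ lies in $C$, and $x_i=x\in S_i$. As $i$ was arbitrary, $X$ is valid.

\paragraph{Unit costs and the gap.}
Let $\Lambda=(2h+1)d$. Replace each label edge by a path with $\Lambda$ edges, and give every edge of the resulting graph cost $1$. In the solution built from a valid matrix, each demand needs at most $2h+1$ of the edges that had cost $0$. So a yes-instance has a solution of cost at most $\Lambda(\nu+1)\le\Lambda M^{m+1}$. In a no-instance, every solution contains more than $w$ of the new paths entirely, and so costs more than $\Lambda M^{2m-3}$. Since $k\le M^{m+1}$, $\eps(m+1)\ge5$, and $d\le k^2$, the gap is at least
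\[
M^{m-4}\ \ge\ (M^{m+1})^{1-\eps}\ \ge\ k^{1-\eps}\ \ge\ d^{1/2-\eps}.
\]
This proves Theorem~\ref{thm:main}. \qed

\medskip
Since $M$ can be taken larger than any given constant, the same reduction with $\eps/2$ in place of $\eps$ also excludes the ratios $O(k^{1-\eps})$ and $O(d^{1/2-\eps})$.

\section{The approximation threshold of patterns with few hubs}\label{sec:hubs}

A \emph{hub pattern of type $(q^+,q^-)$} consists of $q^+$ \emph{out-hubs}, $q^-$ \emph{in-hubs}, and any number of \emph{leaves}. It has an edge from each out-hub to each leaf, and from each leaf to each in-hub. The following theorem is the source of all remaining lower bounds.

\begin{thm}\label{thm:hubs}
Let $q=q^++q^-\ge2$ and $\eps>0$ be constants. It is \textup{W[1]}-hard for parameter $k$ to approximate DSN within $q-\eps$ on hub patterns of type $(q^+,q^-)$. The pattern produced by the reduction depends only on $\kappa$.
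\end{thm}
\begin{proof}
We may assume that $\eps<1$ is rational. Take an instance of \pname{Row Selection} produced by Lemma~\ref{lem:rows}, and set
\[
\gamma=\frac\eps2,\qquad\eta=\frac{\gamma}{q^2h},\qquad\mu=\Bigl\lceil\frac{3q^2}{\eta\gamma}\Bigr\rceil,\qquad M=\Bigl\lceil\frac{3q^3h^2\mu^{h+2}}{\gamma}\Bigr\rceil+1.
\]
For $j\in[M]$ let $\beta_j=(1,j,\dots,j^{h-1})$. Any $h$ of these vectors are linearly independent, so a proper subspace of $\Q^h$ contains fewer than $h$ of them. For $x\in S_i$, the number $\ip x{\beta_j}$ lies in $I=\{0,\dots,hM^h\sigma\}$. For $\omega\in[M]^h$ we write $\omega_{<i}=(\omega_1,\dots,\omega_{i-1})$.

\paragraph{Construction.}
The hubs are $r_1,\dots,r_q$. There is a leaf $t_{c,\omega}$ for every $c\in[M]^q$ and $\omega\in[M]^h$. Informally, $c_a$ selects the test applied by hub $r_a$, and $\omega_i$ selects the fingerprint taken of row $i$. The \emph{gadget} of the leaf contains pairwise vertex-disjoint edges $e_{c,\omega,f}$ of cost $M^{-(q+h)}$, one for each $f\in I^h$. Edges of cost $0$ lead from $t_{c,\omega}$ to the tail of each $e_{c,\omega,f}$, and from its head back to $t_{c,\omega}$.

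Each hub is joined to the gadgets by its own \emph{selector}. We first describe the selector of an out-hub $r_a$. For $i\in[h]$, a \emph{node of level $i$} is a triple $(a,j,\omega')$ with $j\in[M]$ and $\omega'\in[M]^{i-1}$. A \emph{state} of this node is a triple $(x,f,z)\in S_i\times I^{i-1}\times I^{i-1}$. Each state of each node of level $i$ is represented by an edge of cost $\eta/M^i$ on two new vertices. We add the following edges of cost $0$.
\begin{itemize}
\item There is an edge from $r_a$ to the tail of each state of level $1$.
\item Let $(x,f,z)$ be a state of a node $(a,j,\omega')$ of level $i$. For every $b\in[M]$, form the extended sequences
\[
\omega''=(\omega',b),\qquad f'=(f,\ip x{\beta_b}),\qquad z'=(z,\ip x{\beta_j}).
\]
If $i<h$, the head of the state has an edge to the tail of the state $(x',f',z')$ of the node $(a,j,\omega'')$, for every $x'\in S_{i+1}$. If $i=h$ and $z'\in C$, it has an edge to the tail of $e_{c,\omega'',f'}$, for every $c$ with $c_a=j$.
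\end{itemize}
The selector of an in-hub is built in the same way, except that all its edges are reversed and it is attached to the heads of the edges $e_{c,\omega,f}$ instead of their tails. The number $k=q+M^{q+h}$ is small, and the number of vertices is at most a small multiple of $n_0^6$.

\paragraph{Matrix $\Rightarrow$ network.}
Let $X$ be a valid matrix with rows $x_1,\dots,x_h$. Take all edges of cost $0$. At each node $(a,j,\omega_{<i})$ take the state
\[
\Bigl(x_i,\ \bigl(\ip{x_\ell}{\beta_{\omega_\ell}}\bigr)_{\ell<i},\ \bigl(\ip{x_\ell}{\beta_j}\bigr)_{\ell<i}\Bigr),
\]
and in the gadget of $t_{c,\omega}$ take the edge with $f=(\ip{x_\ell}{\beta_{\omega_\ell}})_{\ell\le h}$. The vector tested after level $h$ is $X\beta_j$, which lies in $C$. So every hub is connected with every leaf in the required direction. The gadgets cost $1$ in total, and each level of each selector costs $\eta$. The solution thus costs $1+qh\eta=1+\gamma/q$.

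\paragraph{Network $\Rightarrow$ matrix.}
We have $(q-\eps)(1+\gamma/q)\le q-\gamma$. Suppose for contradiction that there is a solution $N$ of cost at most $q-\gamma$, but no valid matrix. Given $c$ and $\omega$, let the \emph{list} $L^a_i\subseteq S_i$ contain the first entries of the states of the node $(a,c_a,\omega_{<i})$ that belong to $N$. Note that $L^a_i$ depends only on $c_a$ and $\omega_{<i}$.

\begin{claim}\label{clm:paths}
For all $c$, $\omega$, and $a$ there is a matrix $X^a$ with rows $x^a_i\in L^a_i$ such that $X^a\beta_{c_a}\in C$, and $N$ contains $e_{c,\omega,f}$ for $f=(\ip{x^a_i}{\beta_{\omega_i}})_{i\le h}$.
\end{claim}
\begin{proof}
By symmetry let $r_a$ be an out-hub, and consider an $r_a\to t_{c,\omega}$ path in $N$. It passes through one state of each level of the selector, and then enters a gadget. All edges leaving a gadget lead into selectors of in-hubs, from which no gadget is reachable. So the path enters the gadget of $t_{c,\omega}$, which means that it has visited the nodes $(a,c_a,\omega_{<i})$. Let $x^a_i$ be the first entry of its state of level $i$. By construction, the edge into the gadget exists only if $X^a\beta_{c_a}\in C$, and it leads to the tail of $e_{c,\omega,f}$ for the stated $f$. The path has to continue along $e_{c,\omega,f}$, as no other edge leaves this vertex.
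\end{proof}

Choose $c$ and $\omega$ uniformly at random. The expected number of edges $e_{c,\omega,f}$ in $N$ equals the cost of $N$ inside all gadgets, which is at most $q-\gamma$. Hence, with probability at least $\gamma/q$, fewer than $q$ of these edges are in $N$. We now bound the probabilities of three bad events.
\begin{enumerate}
\item[(E1)] \emph{Some list has more than $\mu$ elements.} The node $(a,c_a,\omega_{<i})$ is uniform among the $M^i$ nodes of its level in its selector. So the expected value of $\sum_{a,i}|L^a_i|$ is at most $q/\eta$. By Markov's inequality, the event has probability at most $q/(\eta\mu)\le\gamma/(3q)$.

\item[(E2)] \emph{For some $i$, the lists $L^1_i,\dots,L^q_i$ have size at most $\mu$, and two different vectors in their union have the same inner product with $\beta_{\omega_i}$.} These lists are independent of $\omega_i$, and each pair of different vectors collides for fewer than $h$ values of $\omega_i$. The probability is at most $h\cdot(q\mu)^2\cdot h/M<\gamma/(3q)$.

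\item[(E3)] \emph{For some $a\ne a'$, the lists $L^a_1,\dots,L^a_h$ have size at most $\mu$, and some matrix $X$ with $i$-th row in $L^a_i$ for all $i$ satisfies $X\beta_{c_{a'}}\in C$.} These lists are independent of $c_{a'}$. None of the at most $\mu^h$ matrices $X$ is valid, so for each of them $\{v\mid Xv\in C\}$ is a proper subspace. The probability is at most $q^2\cdot\mu^h\cdot h/M<\gamma/(3q)$.
\end{enumerate}
Consequently there are $c$ and $\omega$ for which no bad event occurs and $N$ contains fewer than $q$ edges $e_{c,\omega,f}$. Then Claim~\ref{clm:paths} gives the same $f$ for two indices $a\neq a'$. As (E1) and (E2) do not occur, $X^a=X^{a'}$. But now $X^a\beta_{c_{a'}}=X^{a'}\beta_{c_{a'}}\in C$, so (E3) occurs, a contradiction.
\end{proof}

\section{Classifying the demand patterns}\label{sec:classes}

It remains to transfer Theorem~\ref{thm:hubs} to a given class $\mc H$. All transformations in this section add only vertices and edges of cost $0$, and they preserve the optimum. Each searches an enumeration of $\mc H$ for a suitable pattern. What is searched for depends only on $\kappa$, so the time of the search and the size of the pattern found are bounded by a computable function of $\kappa$.

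\subsection{Arbitrary classes}

A \emph{pure out-diamond} is a hub pattern of type $(2,0)$. A \emph{flawed out-diamond} has one more vertex, with an edge to each of the two hubs. Reversing all edges gives the pure and flawed \emph{in-diamonds}. To \emph{identify terminals} of a pattern means to contract the classes of a partition of its vertices, discarding loops, duplicate edges, and isolated vertices. We use the following structural result.

\begin{lem}[Feldmann and Marx {\cite[Section~5.2]{FM}}]\label{lem:FM}
Let $\mc H'$ be closed under identifying terminals and under transitive equivalence, and suppose that $\mc H'$ is not contained in any $\mc C^*_{\lambda,\delta}$. Then $\mc H'$ includes one of the following five families entirely: the directed cycles, the pure out-diamonds, the pure in-diamonds, the flawed out-diamonds, or the flawed in-diamonds.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
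We first show that each of the five families is W[1]-hard to approximate within $2-\eps$. For pure diamonds this is Theorem~\ref{thm:hubs} with type $(2,0)$ or $(0,2)$. For flawed diamonds we add the extra terminal to $G$, with its two demands as edges of cost $0$. As it is a source or a target, it lies on no path for any other demand.

For cycles, take an instance of type $(1,1)$ with out-hub $r_1$ and in-hub $r_2$. Add an edge $r_2r_1$ of cost $0$, and replace the pattern by a cycle through all terminals. A solution for the hub pattern becomes a solution for the cycle by adding $r_2r_1$. Conversely, a solution for the cycle has paths from $r_1$ to all leaves and from all leaves to $r_2$. None of these uses $r_2r_1$, since paths are simple. So the optimum is unchanged.

Let $\mc H'$ be the closure of $\mc H$ under the two operations. By Lemma~\ref{lem:FM} it includes one of the five families. We pass from this family to $\mc H$ by the reduction of~\cite[Section~5.1]{FM}, which we recall to see that it preserves the optimum. Given an instance with pattern $H'\in\mc H'$, enumerate $\mc H$ until a pattern appears from which $H'$ can be derived. This can be tested, as the operations do not increase the number of vertices. Then undo the operations one at a time. Transitive equivalence does not affect which subgraphs are solutions. To undo an identification, let the merged terminal represent one member of its class, add the other members to $G$ as new vertices, and join the class by a directed cycle of cost $0$. A class that was discarded as an isolated vertex gets such a cycle on new vertices only. Contracting the cycles gives back the previous instance, up to isolated vertices, so the optimum stays the same.
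\end{proof}

\subsection{One-way classes}

In a one-way pattern, unwanted demands can be satisfied for free without affecting the others.

\begin{lem}\label{lem:embed}
Let $H$ be a one-way pattern and $F\subseteq E(H)$. Let $\pi$ map the endpoints of $F$ to the vertices of a pattern $H'$ such that $E(H')=\{\pi(u)\pi(v)\mid uv\in F\}$. Then any instance $(G',H')$ can be transformed in polynomial time into an instance $(G,H)$ with the same optimum.
\end{lem}
\begin{proof}
Add the vertices of $H$ to $G'$ as new vertices. For each $uv\in F$ add the edges $u\pi(u)$ and $\pi(v)v$, and for each $uv\in E(H)\setminus F$ add the edge $uv$. All new edges have cost $0$, so we may assume that every solution contains them. Each new vertex is a source or a target of $G$, and hence is not an internal vertex of any path. Thus a demand $uv\in F$ is satisfied exactly if the solution has a $\pi(u)\to\pi(v)$ path inside $G'$, and all other demands are always satisfied.
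\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oneway}]
Suppose first that $\rho<\infty$, and let $\delta$ be as in the definition of $\rho$. Given $H\in\mc H$, find by brute force at most $\rho$ vertices that cover all but at most $\delta$ edges. Since $H$ is one-way, the edges at each of them form an in-star or an out-star. Adding the uncovered edges to one of the stars, we write $H$ as a union of at most $\rho$ patterns of $\mc C_{1,\delta}$. Each can be solved optimally in FPT time by the algorithm of~\cite{FM}, at a cost no larger than the optimum for $H$. The union of the solutions is a $\rho$-approximation.

For the lower bound, let $2\le\rho<\infty$. For every $\Delta$, some pattern of $\mc H$ has $\rho$ vertices of degree at least $\Delta$. Otherwise we could drop a vertex of degree less than $\Delta$ from every cover of size $\rho$, and $\rho-1$ vertices would always cover all but $\delta+\Delta$ edges. Among these $\rho$ vertices, some number $q^+$ of sources occurs for infinitely many $\Delta$, and hence for all $\Delta$. Apply Theorem~\ref{thm:hubs} with type $(q^+,\rho-q^+)$ and $\eps=\rho-\alpha$, and let the resulting pattern $H'$ have $\ell$ leaves. Find $H\in\mc H$ with $q^+$ sources and $\rho-q^+$ targets of degree at least $\rho(\ell+1)$. These vertices are the roots of $\rho$ vertex-disjoint stars with $\ell$ edges each, which can be chosen greedily. Let $F$ be the union of the stars. Let $\pi$ map the roots bijectively to hubs of the corresponding kind, and the leaves of each star bijectively to the leaves of $H'$. Lemma~\ref{lem:embed} completes the reduction.

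Finally, if $\rho=\infty$, then the patterns of $\mc H$ have unbounded vertex cover number, and so they contain arbitrarily large matchings. Taking for $F$ a matching with $|E(H')|$ edges, Lemma~\ref{lem:embed} applies to every pattern $H'$. Theorem~\ref{thm:hubs} with any $q>\alpha$ then gives the claimed hardness.
\end{proof}

\end{document}
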